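\documentclass[reqno,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\de}{\delta}
\newcommand{\ep}{\varepsilon}
\newcommand{\ka}{\kappa}
\newcommand{\si}{\sigma}
\newcommand{\om}{\omega}
\newcommand{\te}{\theta}
\newcommand{\fy}{\varphi}
\newcommand{\p}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\lec}{\lesssim}
\newcommand{\gec}{\gtrsim}
\newcommand{\LR}[1]{\langle #1\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}
\title{Small energy scattering for the Gross--Pitaevskii equation\\ and the optimal low frequency range}
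\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that small perturbations of the constant equilibrium of the Gross--Pitaevskii equation scatter in unweighted Sobolev spaces in every dimension $d\ge3$, and we find the exact range of low frequency exponents for which the equilibrium is Lipschitz stable. In three dimensions the range ends at the energy space: every solution of small energy scatters, with no assumption of symmetry, angular regularity or spatial decay.
\end{abstract}

\section{Introduction}

The Gross--Pitaevskii equation for $\psi:\R\times\R^d\to\C$,
\begin{equation}\label{GP}
 i\p_t\psi=-\Delta\psi+(|\psi|^2-1)\psi,\qquad |\psi|\to1\quad(|x|\to\infty),
\end{equation}
describes a condensate or superfluid with unit density at infinity. It conserves the energy
\[
 E(\psi)=\int|\na\psi|^2+\tfrac12(|\psi|^2-1)^2\,dx .
\]
For $d=3,4$, a function of finite energy is, up to a constant phase, $\psi=1+u$ with $u\in\dot H^1$, and it generates a unique global solution in the energy space \cite{Ge,KOPV}. Some solutions do not disperse, since there are traveling waves. Their energy can be arbitrarily small for $d=2$, but it has a positive lower bound for $d=3$ \cite{BGS}. Gustafson, Nakanishi and Tsai \cite{GNT3}, making precise a conjecture of B\'ethuel and Saut, conjectured that all three-dimensional solutions below that bound scatter. To our knowledge this has been open even for arbitrarily small energy. We settle the small energy case as part of a theorem for all $d\ge3$.

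The perturbation $u=\psi-1=u_1+iu_2$ solves
\begin{equation}\label{equ}
 i\p_tu+\Delta u-2\Re u=u^2+2|u|^2+|u|^2u .
\end{equation}
Following \cite{GNT1}, put
\[
 K=(2-\Delta)^{-1},\quad U=\sqrt{-\Delta K},\quad H=\sqrt{-\Delta(2-\Delta)},\quad Vv=U\Re v+i\Im v,
\]
so that the solutions of the linearized equation are $Ve^{-itH}v$. Let $H^{\si,s}=U^{-\si}H^s(\R^d)$. This space is $\dot H^\si$ at low frequency and $\dot H^s$ at high frequency. The energy space is not linear, so we also need the quadratic correction of $V^{-1}$ found in \cite{GNT2},
\[
 Mu:=V^{-1}(u+K|u|^2)=U^{-1}(u_1+K|u|^2)+iu_2 .
\]

\begin{theorem}[Stability and scattering]\label{main}
Let $d\ge3$, $s\ge d/2-1$ and
\begin{equation}\label{range}
 -\frac{d-3}2\le\si\le\frac{d-1}2 .
\end{equation}
If $u(0)$ and $Mu(0)$ are small enough in $H^{\si,s}$, then \eqref{equ} has a global solution for which $u$ and $Mu$ are continuous and uniformly small in $H^{\si,s}$. There are $v_\pm\in H^{\si,s}$ such that
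\begin{equation}\label{scat}
 \|Mu(t)-e^{-itH}v_\pm\|_{H^{\si,s}}+\|u(t)-Ve^{-itH}v_\pm\|_{H^{\si,s}}\to0\qquad(t\to\pm\infty).
\end{equation}
The maps $v_\pm\mapsto Mu(t)$ are bi-Lipschitz homeomorphisms between neighborhoods of $0$ in $H^{\si,s}$, uniformly in $t$. If $\si\le d/2-1$, all of this also holds with $V^{-1}$ in place of $M$.
\end{theorem}

A uniqueness class is given in Section \ref{sec:proof}. The case $\si=s=1$ reads as follows.

\begin{corollary}[Small energy scattering]\label{cor}
Let $d=3$ or $4$. There is $E_*>0$ such that for every solution $\psi=1+u$ of \eqref{GP} with $u\in C(\R;\dot H^1)$ and $E(\psi)<E_*$ there are $v_\pm\in\dot H^1$ for which $u^\pm=Ve^{-itH}v_\pm$ satisfies
\[
 \|\na(u-u^\pm)(t)\|_{L^2}+\big\||\psi(t)|^2-1-2\Re u^\pm(t)\big\|_{L^2}\to0\qquad(t\to\pm\infty).
\]
Moreover $E(\psi)=\|\na v_\pm\|_{L^2}^2$, and $u(0)\mapsto v_\pm$ is a homeomorphism from $\{E<E_*\}$ onto $\{\|\na v\|^2_{L^2}<E_*\}$.
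\end{corollary}

Here the distance between $\psi$ and $\psi'$ is $\|\na(\psi-\psi')\|_{L^2}+\||\psi|^2-|\psi'|^2\|_{L^2}$. Neither end of \eqref{range} can be moved. In particular, for $d=3$ the energy space is an endpoint.

\begin{theorem}[Optimality]\label{sharp}
Let $d\ge3$, $s\ge d/2-1$, and let $\de>0$ be small.
\begin{enumerate}
\item[(i)] If $\si<-(d-3)/2$, there are solutions $u^k$ with $\|Mu^k(0)\|_{H^{\si,s}}\lec\de$ and $\sup_t\|Mu^k(t)\|_{H^{\si,s}}\to\infty$.
\item[(ii)] If $\si>(d-1)/2$, there are solutions $u^k,\tilde u^k$ such that $Mu^k(0)$ and $M\tilde u^k(0)$ are $O(\de)$ in $H^{\si,s}$ and their difference tends to $0$, while $\sup_t\|Mu^k(t)-M\tilde u^k(t)\|_{H^{\si,s}}\gec\de^2$.
\end{enumerate}
These are small solutions given by Theorem \ref{main} at the nearer end of \eqref{range}.
\end{theorem}

Theorem \ref{main} was proved in \cite{GNT1}, in terms of $V^{-1}$, for $d\ge4$, $s=d/2-1$ and $|\si|\le\frac{d-3}2-\frac1d$. For $d=3$, scattering was known for small data in a weighted space \cite{GNT3}. The closest result is due to Guo, Hani and Nakanishi \cite{GHN}, who treat small energy data that are radial, or have one small angular derivative in the energy space. Final state problems are solved in \cite{GNT2,GNT3,NY}. Small energy scattering for $d=4$ is already asserted in the introduction of \cite{GNT3}, so the new case of Corollary \ref{cor} is $d=3$. Our argument is perturbative and does not decide the conjecture up to the traveling wave threshold.

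The obstacle for $d=3$ is that Strichartz estimates do not control quadratic terms globally in time, while $H$ has a large set of three-wave resonances. Bejenaru, Borges and Chan \cite{BBC} recently overcame this for the Schr\"odinger equation with nonlinearity $c_1u^2+c_2\bar u^2$, by transferring trilinear restriction theorems to the space $V^2$. We also prove a trilinear estimate in $V^2$, and it rests on the same geometry: three transversal surfaces, as in the nonlinear Loomis--Whitney inequality \cite{BCW,BHT}, with curvature in a remaining direction. Our proof is different and uses no trilinear restriction theorem. We square the Duhamel integral, and show by H\"ormander's oscillatory integral theorem that distant times are weakly correlated.

Two more difficulties occur at the ends of \eqref{range}. The interaction of a long sound wave with a short wave is scale invariant there, so it has to be summed over the long wavelengths without any loss. We do this with the atomic decomposition used by Keel and Tao \cite{KT}, applied on the Fourier side. Also, as observed in \cite{GHN}, cubic terms containing $u_2^2$ are too singular at low frequency. They were removed there by changing the quadratic transform. We add a cubic term to $M$ instead.

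Section 2 contains the estimates for the linear flow, and Section 3 the trilinear estimate. The normal form is computed in Section 4. Theorem \ref{main} and its corollary are proved in Section 5, and Theorem \ref{sharp} in Section 6.

\section{Linearized evolution}

From now on $d\ge3$, the numbers $\la\le\mu$ are dyadic, and
\[
 \ka=\tfrac{d-3}2,\qquad l=\min(\la,1),\qquad m=\min(\mu,1),\qquad \La=m/l .
\]
A function has \emph{frequency} $\la$ if its Fourier support lies in $\{|\xi|\sim\la\}$. Littlewood--Paley pieces are written $f_\la$, and $L^pL^r=L^p_t(\R;L^r_x)$. A \emph{free wave} is a function $e^{-itH}\fy$. The symbol $H(r)=r\sqrt{2+r^2}$ satisfies $H'\sim\LR r$, $H''\sim\min(r,1)$ and $H'^2-2\sim r^2$.

Let $k_t$ be the kernel of $e^{-itH}$ composed with a smooth cut-off to frequency $\la$. By \cite[Theorem 2.1]{GNT1} and \cite[Lemma 2.1]{GNT3},
\begin{equation}\label{disp}
 \|k_t\|_{L^\infty}\lec\min\big(l^{(d-2)/2}|t|^{-d/2},\ \la^d(1+\la|t|)^{-(d-1)/2}\big).
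\end{equation}
Hence, by \cite{KT}, for $\fy$ of frequency $\la$ and $r<\infty$,
\begin{align}
 \|e^{-itH}\fy\|_{L^pL^r}&\lec l^{(d-2)/(dp)}\|\fy\|_2 &&\text{if }\ \tfrac2p=d(\tfrac12-\tfrac1r),\ p\ge2,\label{SS}\\
 \|e^{-itH}\fy\|_{L^pL^r}&\lec \la^{d/2-d/r-1/p}\|\fy\|_2 &&\text{if }\ \tfrac2p\le(d-1)(\tfrac12-\tfrac1r),\ p>2.\label{SW}
\end{align}

Let $V^2_H$ be the space of right-continuous $f:\R\to L^2$ with finite norm
\[
 \|f\|_{V_H^2}=\|f\|_{L^\infty L^2}+\sup_{t_0<t_1<\cdots}\Big(\sum_j\|e^{it_{j+1}H}f(t_{j+1})-e^{it_jH}f(t_j)\|_2^2\Big)^{1/2}.
\]
A \emph{step wave} with $N$ steps is $f=\sum_{i=1}^N1_{I_i}(t)e^{-itH}\fy_i$ with disjoint intervals $I_i$. We put $[f]=(\sum\|\fy_i\|_2^2)^{1/2}$, so that $\|f\|_{V^2_H}\lec[f]$. We use the following standard facts (see \cite[Section 2]{HHK}).
\begin{enumerate}
\item[(V1)] If $\|f\|_{V^2_H}\le1$, then $f=\sum_{k\ge0}2^{-k}f^k$, where $f^k$ has $O(4^k)$ steps of $L^2$ norm $O(1)$ and no larger Fourier support than $f$. Thus \eqref{SS} and \eqref{SW} extend to $V^2_H$ for $p>2$.
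\item[(V2)] Let $f^{<L}(t)=\int L\chi(Lt')e^{-it'H}f(t-t')\,dt'$, where $\hat\chi\in C_0^\infty(-1,1)$ and $\int\chi=1$. Then $\|f^{<L}\|_{V^2_H}+L^{1/2}\|f-f^{<L}\|_{L^2L^2}\lec\|f\|_{V^2_H}$.
\item[(V3)] $\|\int_0^te^{-i(t-t')H}F(t')dt'\|_{V^2_H}\lec\sup|\iint F\bar f\,dxdt|$, where $f$ runs over the step waves with bounded time support and $[f]\le1$.
\end{enumerate}

\subsection{Bilinear estimate}
In Sections 2 and 3 we fix $\ep=1/200$ and $1/q=1/2+\ep$. We call $\fy$ a \emph{$\nu$-atom} if $|\hat\fy|\le\nu^{-d/2}$ and $\hat\fy$ vanishes outside a set of measure $\nu^d$. The first estimate below is of the type studied by Candy \cite{Ca}. We give a direct proof, which also yields the second.

\begin{lemma}\label{bil}
Let $f,g$ be free waves of frequencies $\la,\mu$. Then
\begin{equation}\label{bil1}
 \|fg\|_{L^qL^2}\lec m^{-17\ep}\la^{\ka+1-2\ep}\|f(0)\|_2\|g(0)\|_2 .
\end{equation}
If $\la\ll m$ and $g(0)$ is a $\nu$-atom, the factor $\|g(0)\|_2$ can be replaced by $\min(\la/\nu,\nu/\la)^\ep$.
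\end{lemma}

\begin{proof}
If $\la\gec m$, let $1/b=2\ep/(d-2)$ and $1/a=1/2-1/b$. Put $f$ in $L^aL^b$ by \eqref{SW} and $g$ in $L^{2b/d}L^a$ by \eqref{SS}. This gives the constant $\la^{\ka+1-2\ep-1/b}$, which suffices.

Now let $\la\ll m$ and $\|g(0)\|_2\le1$. Let $\Pi$ be a smooth cut-off to frequency $\la$ with $\Pi f=f$. By duality we must bound $\|\int e^{itH}\Pi(\bar gw)dt\|_2^2$ for $w\in L^{q'}L^2$. It equals $\sum_\rho b_\rho(w,w)$, where $\rho\ge1$ is dyadic, $R=\rho/\la$, and
\[
 b_\rho(w,w')=\iint_{R/2<|t-t'|\le R}\LR{e^{it'H}\Pi(\bar gw)(t'),e^{itH}\Pi(\bar gw')(t)}\,dt\,dt',
\]
with no lower restriction on $|t-t'|$ when $\rho=1$. We estimate $b_\rho$ in two ways.

First, write it with the kernel $k_t$ of $e^{-itH}\Pi^2$ and use Cauchy--Schwarz, grouping $g(t)$ with $w(t')$ and $g(t')$ with $w'(t)$. This gives
\[
 |b_\rho|\lec I\|w\|_{L^2L^2}\|w'\|_{L^2L^2},\qquad I=\sup_{t_0,x_0}\iint|k_t(x)||g(t_0+t,x_0+x)|^2dxdt,
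\]
where $|t|$ is restricted as $|t-t'|$ was. We claim that
\begin{equation}\label{claimI}
 I\lec\la^{d-1}\min(1,m^{-1}\rho^{-1/8}).
\end{equation}
By \eqref{disp}, $I\lec\la^{d-1}\rho^{-\ka}$, which settles $d\ge4$. For $d=3$ it gives the bound $\la^2$, and \eqref{disp} also gives $I\lec\la\rho^{-1/2}$. So we may assume $d=3$ and $1<\rho\le\la^{-4}$, and by translation $(t_0,x_0)=0$.

Put $W=CR\rho^{-1/4}$ and $E_W=\{|t|\le R,\ ||x|-\sqrt2|t||\le W\}$. The group speed at frequency $\la$ is $\sqrt2+O(\la^2)$. Outside $E_W$ the phase of $k_t$, in the variable $\xi/\la$, therefore has gradient $\gec\rho^{3/4}$ and higher derivatives $O(\rho)$. So $k_t=O(\la^3\rho^{-10})$ there, which is negligible. On $E_W$ we have $|k_t|\lec\la^2/R$, and it remains to show that
\begin{equation}\label{cone}
 \iint_{E_W}|g|^2dxdt\lec (RW)^{1/2}/m .
\end{equation}
Let $g^\xi=\phi(W(-i\na-\xi))g$, where $\phi\in C_0^\infty$ and $|\check\phi|\ge1$ on the unit ball. Plancherel's theorem gives
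\[
 \iint_{E_W}|g|^2\lec W^3\int\!\!\iint_{E_{2W}}|g^\xi|^2dxdt\,d\xi,\qquad W^3\int\|g^\xi(0)\|_2^2\,d\xi\lec1 .
\]
Only $|\xi|\sim\mu$ occurs, and there $R|\na^2H|W^{-2}\lec\la/m\le1$. Hence for $|t|\le R$, $|g^\xi(t,x)|^2$ is bounded by a constant times the value at $x-t\na H(\xi)$ of $W^{-3}\LR{\cdot/W}^{-4}*|g^\xi(0)|^2$. If $(t,y+t\na H(\xi))\in E_{2W}$, then the quadratic polynomial $|y+t\na H(\xi)|^2-2t^2$ is $O(RW)$. Its leading coefficient is $\gec m^2$, so these $t$ form a set of measure $\lec(RW)^{1/2}/m$. This proves \eqref{cone} and \eqref{claimI}.

For the second estimate, let $a(t)=\sup_x\|g(t)\|^2_{L^2(B(x,1/\la))}$ and $\Xi=\la^2\int a^2dt$. Cutting space into cubes of side $1/\la$, we get $\|\Pi(\bar gw)\|_2^2\lec\la^da\|w\|_2^2$. Thus
\[
 |b_\rho|\lec\rho\la^{d-2}\,\Xi^{1/2}\|w\|_{L^4L^2}\|w'\|_{L^4L^2}.
\]
Interpolate the two bounds with weights $1-4\ep$ and $4\ep$, sum over $\rho$ and take the square root. The result is
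\[
 \|fg\|_{L^qL^2}\lec m^{-16\ep}\la^{\ka+1-2\ep}\,\Xi^\ep\|f(0)\|_2 .
\]
H\"older's inequality and \eqref{SS} with $p=2$ give $\la^2\int a\,dt\lec1$. So $\Xi\lec\sup a\le1$, and \eqref{bil1} follows.

Let $g(0)$ be a $\nu$-atom. Then $|g|\lec\nu^{d/2}$, so $\Xi\lec(\nu/\la)^d$. We also have
\[
 \int a^2dt\le\iiint_{|y|\le2/\la}|g(t,x+y)g(t,x)|^2dxdydt\lec\frac1\la\iint\frac{|\hat g(0,\xi)\hat g(0,\xi')|^2}{|\na H(\xi)-\na H(\xi')|}\,d\xi d\xi' .
\]
For the last step, split the frequencies according to the largest component $j$ of $\na H(\xi)-\na H(\xi')$, and apply Plancherel's theorem in all variables but $y_j$. The map $\xi_j\mapsto H(\xi)+H(\zeta-\xi)$ is at most two-to-one by convexity. Since $|\na H(\xi)-\na H(\xi')|\gec m|\xi-\xi'|$, we obtain $\Xi\lec\la/(m\nu)$, which completes the proof.
\end{proof}

By Khintchine's inequality, \eqref{bil1} extends to $\ell^2$-valued free waves. A step wave is pointwise bounded by the square function of its steps. Hence \eqref{bil1} holds for step waves, with $[f][g]$ on the right.

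\subsection{Oscillatory integral estimate}
Let $g_1,g_2,g_3$ be real functions on a fixed ball about $0\in\R^d$, bounded in every $C^k$, with
\[
 g_j(0)=0,\qquad\na g_1(0)=e_1,\qquad\na g_2(0)=\na g_3(0)=0,\qquad|\p_3^2g_3(0)|\gec1 .
\]
For $\La_0,\La_1,\La_2\ge1$ put $\phi_1=\La_0g_1$, $\phi_2=g_2$, $\phi_3=\La_1(\La_2x_2+g_3)$ and
\[
 \mathcal G(t,\zeta)=\int e^{it[\phi_3(\zeta)-\phi_1(x)-\phi_2(\zeta-x)]}a_1(x)a_2(\zeta-x)\,dx .
\]

\begin{lemma}\label{osc}
There is $c_0>0$ with the following property. Let $a_1,a_2\in L^2$ be supported in $|x|\le c_0$, let $\chi\in C_0^\infty(\R)$ be supported in $[1/2,2]$, and let $\rho\ge1$, $R=\rho/\La_1$. Then for any family of disjoint bounded intervals $J$,
\[
 \sum_J\Big|\int_J\!\int_J\chi\Big(\frac{t-t'}R\Big)\LR{\mathcal G(t'),\mathcal G(t)}\,dt\,dt'\Big|\lec\frac{\log^2(2\rho)}{\La_0\,\rho^{1/2}}\|a_1\|_2^2\|a_2\|_2^2 .
\]
The constants depend only on $d$, $\chi$ and the bounds for $g_j$.
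\end{lemma}

\begin{proof}
Let $x,y$ be the arguments of $a_1$ in the two factors, and write $\zeta=x+y+k$. Put
\begin{gather*}
 F_k(x)=a_1(x)\overline{a_2(x+k)},\qquad p(x)=\phi_1(x)-\phi_2(x+k),\\
 \Psi(x,y)=\phi_3(x+y+k)-\phi_2(x+k)-\phi_2(y+k).
\end{gather*}
Then $\int\|F_k\|_2^2dk=\|a_1\|_2^2\|a_2\|_2^2$ and
\[
 \LR{\mathcal G(t'),\mathcal G(t)}=\iiint e^{-i(t-t')\Psi-it'p(x)+itp(y)}F_k(x)\overline{F_k(y)}\,dxdydk .
\]
Fix $|k|\le2c_0$, and use $p/\La_0$ in place of the first coordinate of both $x$ and $y$. This change has derivative $I+O(c_0)$. In the new coordinates $\Psi=\La_1(\La_2(x_2+y_2)+\Psi_0+\text{const})$, where $\Psi_0$ is bounded in every $C^k$, $|\na\Psi_0|\lec c_0$ and $|\p_{x_3}\p_{y_3}\Psi_0|\gec1$. Let $\be(x,y)$ be a smooth cut-off to $|x|,|y|\lec c_0$, equal to $1$ on the support of the integrand, and set
\[
 B_J(F)=\int_J\!\int_J\chi\Big(\frac{t-t'}R\Big)\iint e^{-i(t-t')\Psi-i\La_0(t'x_1-ty_1)}\be F(x)\overline{F(y)}\,dxdy\,dt\,dt' .
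\]
It suffices to prove $\sum_J|B_J(F)|\lec\La_0^{-1}\rho^{-1/2}\log^2(2\rho)\|F\|_2^2$.

\emph{Step 1.} Fix $x_1,y_1$ and $\om\in\R$. We show that the kernel $\be\int\chi(r/R)e^{-ir(\Psi-\om)}dr$ defines an operator of norm $\lec R\rho^{-3/2}$ on $L^2(\R^{d-1})$.

We may freeze $x_j,y_j$ for $j\ge4$, since they range over a bounded set. We pass to the variables $X=(\La_2x_2,x_3)$ and $Y=(\La_2y_2,y_3)$, and drop the resulting factor $\La_2^{-1}$. The kernel is $\be R\hat\chi(\rho\Theta)$ with $\Theta=X_1+Y_1+\Psi_0+\text{const}$. Cut $X_1$ and $Y_1$ smoothly into intervals of length $c_0$. The pairs of intervals on which $|\Theta|\ge c_0$ contribute $O(R\rho^{-10})$ in total, by Schur's test. Each interval belongs to $O(1)$ of the other pairs, and on them $|\Theta|\lec c_0$. As in \cite[Chapter XI]{St}, we add one variable on each side by writing
\[
 \hat\chi(\rho\Theta)=\int X_0\,\chi(X_0Y_0)e^{-i\rho X_0Y_0\Theta}dY_0\qquad(X_0\sim1).
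\]
The mixed Hessian of $X_0Y_0\Theta$ in $(X_0,X)$ and $(Y_0,Y)$ has determinant $-(X_0Y_0)^2\p_{x_3}\p_{y_3}\Psi_0+O(c_0)$. H\"ormander's theorem \cite{Ho} says that an operator on $L^2(\R^3)$ with kernel $e^{i\rho\Phi}b$, where $b\in C_0^\infty$ and the mixed Hessian of $\Phi$ is nondegenerate, has norm $O(\rho^{-3/2})$. This gives the claim.

The bound is uniform in $\om$, so we may also insert a cut-off $1_{r<|J|}$. Indeed, on $[R/2,2R]$ it agrees, outside an interval of length $R\rho^{-3/2}$, with a trapezoid whose Fourier transform has $L^1$ norm $O(\log2\rho)$. The resulting operator $\mathcal K(x_1,y_1;\om)$ has norm $\lec\mathcal E:=R\rho^{-3/2}\log2\rho$. By differentiating the kernel, it is Lipschitz in $(x_1,y_1)$ with constant $O(R\rho)$.

\emph{Step 2.} Let $J=(t_0,t_1)$. Put $t=t'+r$ and integrate over $t'\in(t_0,t_1-r)$. Then $B_J$ has, in the variables $x_1,y_1$, the operator-valued kernel
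\[
 \frac{e^{it_1\La_0(y_1-x_1)}\mathcal K(x_1,y_1;\La_0x_1)-e^{it_0\La_0(y_1-x_1)}\mathcal K(x_1,y_1;\La_0y_1)}{i\La_0(y_1-x_1)},\qquad|x_1|,|y_1|\le1 .
\]
Replace the two operators by $\mathcal K(x_1,x_1;\La_0x_1)$ and $\mathcal K(y_1,y_1;\La_0y_1)$. We get two Hilbert transforms, composed with operators of norm $O(\mathcal E/\La_0)$. The kernel of the error has norm $\lec\mathcal E\La_0^{-1}\min(\rho^{5/2},|x_1-y_1|^{-1})$. Hence
\begin{equation}\label{oneJ}
 |B_J(F)|\lec(\La_0\La_1)^{-1}\rho^{-1/2}\log^2(2\rho)\|F\|_2^2 .
\end{equation}

\emph{Step 3.} Let $\tilde F(\om)\in L^2(\R^{d-1})$ be the Fourier transform of $F$ in $x_1$. Define $F_J$ by restricting $\tilde F$ to $\operatorname{dist}(\om,\La_0J)\le C\rho$. Only intervals with $|J|\ge R/2$ matter, and for them these sets have overlap $O(1+\La_1/\La_0)$. So \eqref{oneJ} gives the required bound for $\sum|B_J(F_J)|$.

In $B_J(F)-B_J(F_J)$, the frequencies $\om,\om'$ of the two factors are such that $\al=(\om-\La_0t',\om'-\La_0t)$ satisfies $|\al|\ge C\rho$. The derivatives of $(t-t')\Psi$ in $(x_1,y_1)$ are $O(\rho)$. For large $C$, integration by parts in $(x_1,y_1)$ therefore bounds the sum of these differences by
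\[
 \iint_{|t-t'|\le2R}\int_{|\al|\ge C\rho}|\al|^{-5}\|\tilde F(\La_0t'+\al_1)\|_2\|\tilde F(\La_0t+\al_2)\|_2\,d\al\,dt\,dt'\lec\frac{R}{\La_0\rho^3}\|F\|_2^2 .
\]
This is acceptable, since $R\le\rho$.
\end{proof}

\section{Trilinear estimate}

For a bounded interval $I$ let $T_I(f_1,f_2,f_3)=\int_I\int f_1f_2f_3\,dxdt$, where any of the factors may be replaced by its complex conjugate.

\begin{theorem}\label{tri}
Let $f_2,f_3$ have frequency $\mu$ and $V^2_H$ norm at most $1$.
\begin{enumerate}
\item[(i)] If $f_1$ has frequency $\la\le\mu$, then
\[
 \sup_I|T_I(f_1,f_2,f_3)|\lec m^{-11/18}\La^{0.35}\la^\ka\|f_1\|_{V^2_H}.
\]
\item[(ii)] If $\fy_\la$ has frequency $\la$ for each dyadic $\la\le m$, then
\[
 \sum_{\la\le m}\sup_I|T_I(e^{-itH}\fy_\la,f_2,f_3)|\lec m^{-11/18}\Big(\sum_{\la\le m}\la^{2\ka}\|\fy_\la\|_2^2\Big)^{1/2}.
\]
\end{enumerate}
\end{theorem}

The exponents are not optimal. We shall only use $0.35<3/8<1-11/18$.

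\subsection{Geometry of resonances}
Put $\Phi(\eta,\xi)=H(\xi+\eta)-H(\xi)-H(\eta)$, $A=\la\operatorname{diag}(1,m,\dots,m)$ and $\tau=(\la^2m)^{-1}$.

\begin{lemma}\label{geo}
Let $|\eta|\sim\la$, $|\xi|\sim|\xi+\eta|\sim\mu$ and $|\Phi(\eta,\xi)|\le c\la\mu m$ with $c$ small. Rotate so that $\xi=|\xi|e_1$ and $\eta$ lies in the plane of $e_1,e_2$. Then there is $\eta_0$ in that plane with $\Phi(\eta_0,\xi)=0$, $|A^{-1}(\eta-\eta_0)|\lec c$ and $|A^{-1}\eta_0|\lec1$. Let $(\xi^1,\xi^2,\xi^3)=(\eta_0,\xi,\xi+\eta_0)$ and $H_j(x)=\tau H(\xi^j+Ax)$. Then:
\begin{enumerate}
\item[(a)] The functions $H_1/\La$, $H_2$, $H_3$ have bounded derivatives of each order $\ge2$ on a fixed ball about $0$, and $\p_3^2$ of each is $\sim1$ at $0$.
\item[(b)] The vectors $\frac\la\mu\na(H_1-H_2)(0)$ and $\na(H_3-H_2)(0)$ lie in the plane of $e_1,e_2$, are bounded, and span an area $\gec1$.
\end{enumerate}
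\end{lemma}

\begin{proof}
Let $r_1=|\eta|$, $r_2=|\xi|$, and define $r_3$ by $H(r_3)=H(r_1)+H(r_2)$. Since
\[
 H(r_1+r_2)-H(r_3)=\int_0^{r_1}\!\!\int_0^{r_2}H''(a+b)\,db\,da\sim\la\mu m,
\]
we have $r_1+r_2-r_3\sim\la m^2$. By hypothesis $||\xi+\eta|-r_3|\lec c\la m^2$. The angle $\vartheta$ between $\eta$ and $\xi$ satisfies $(r_1+r_2)^2-|\xi+\eta|^2=4r_1r_2\sin^2(\vartheta/2)$. So the angle $\vartheta_0$ at which $|\xi+\eta|=r_3$ satisfies $\vartheta_0\sim m$. We have $\vartheta_0\le2\pi/3$, because $r_3\ge r_1,r_2$, and so $|\vartheta-\vartheta_0|\lec cm$. Rotating $\eta$ to the angle $\vartheta_0$ gives $\eta_0$.

Suppose that $|\zeta|=r\lec\mu$, and that $\zeta$ makes an angle $O(m)$, at most $3\pi/4$, with $e_1$. Then
\begin{equation}\label{der}
 |(A\na)^\al H(\zeta)|\lec\la^{|\al|}r^{2-|\al|}m^2/\min(r,1)\qquad(|\al|\ge2).
\end{equation}
For $m=1$ this is the usual symbol estimate. For $m<1$, write $H/\sqrt2$ as $\zeta_1+(|\zeta|^2-\zeta_1^2)/(|\zeta|+\zeta_1)$ plus a symbol of order $3$, and \eqref{der} is clear for each term. Also $\na H(\xi^j)=a_j\xi^j$ and $\p_3^2H(\xi^j)=a_j$, where $a_j=H'(r_j)/r_j\sim1/\min(r_j,1)$. This proves (a).

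Write $v_j=\na H(\xi^j)$. By \eqref{der} on the segment from $\xi^2$ to $\xi^3$, and since $v_1-v_2=(O(m^2),O(m),0,\dots)$ when $\mu\le1$,
\begin{equation}\label{grad}
 |A(v_3-v_2)|\lec\la^2m,\qquad|A(v_1-v_2)|\lec\la\mu m .
\end{equation}
These upper bounds use only the sizes of the frequencies and of the angle. For the lower bound we compute
\[
 |(v_3-v_2)\wedge(v_1-v_2)|=a_1a_2a_3\Big|\frac1{a_1}+\frac1{a_2}-\frac1{a_3}\Big|\,|\xi\wedge\eta_0| .
\]
Here $2/a_j=b(H(r_j))$ with $b(h)=h/\sqrt{1+h^2}$, and $-b''(h)=3h(1+h^2)^{-5/2}$. Therefore
\[
 \frac2{a_1}+\frac2{a_2}-\frac2{a_3}=\int_0^{H(r_1)}\!\!\int_0^{H(r_2)}|b''(h+h')|\,dh'dh\gec lm^2\sim\frac1{a_1a_2a_3}.
\]
So the wedge product is $\gec|\xi\wedge\eta_0|\sim\la\mu m$. Multiplying by $\frac\la\mu\tau^2\la^2m$ gives (b).
\end{proof}

\subsection{Proof of Theorem \ref{tri}}
We absorb $1_I$ into $f_2$, write $T$ for the integral over all times, and normalize $\|f_1\|_{V^2_H}=1$. In (ii) we may assume $\la\ll m$, since (i) covers the other $O(1)$ terms.

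\emph{Large modulation.} Let $L=c_1\la\mu m/3$, where the constant $c_1$ is much smaller than $c_0$. By \eqref{SW} for the pairs $(a,b)$ and $(b,a)$, with $b=4(d-1)$ and $1/a+1/b=1/2$, we have $\|f_1f_j\|_{L^2L^2}\lec\la^{\ka+1}(\mu/\la)^{1/4}$ for $j=2,3$. By (V2), replacing $f_2,f_3$ by $f_2^{<L},f_3^{<L}$ thus costs $m^{-1/2}\la^\ka(\la/\mu)^{1/4}$. This is acceptable for both (i) and (ii).

Next use Bernstein's inequality and the $L^4L^r$ estimates \eqref{SS} with $d/r=d/2-1/2$ and \eqref{SW} with $d/r=d/2-3/4$. They bound the part of $f_2f_3$ at frequency $\la$ by $\la^\ka\min(\la^{1/2}m^{1/6},\mu)$ in $L^2L^2$. So replacing $f_1$ by $f_1^{<L}$ costs $\la^\ka$ if $\mu\ge1$. If $\mu\le1$ it costs
\[
 \la^\ka\min(m^{-5/6},m^{-1/2}\La^{1/2})\le\la^\ka m^{-11/18}\La^{1/3}.
\]
In (ii) there is no such term, because $f_1^{<L}=f_1$.

\emph{Reduction to cells.} Only frequencies with $|\pm H\pm H\pm H|\le3L$ contribute to $T(f_1^{<L},f_2^{<L},f_3^{<L})$. As $H(\mu)\gec\la\mu m$, the integral vanishes unless, after conjugating and relabeling factors of comparable frequency, the integrand is $f_1f_2\bar f_3$.

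Divide the three annuli into \emph{cells}, each the product of a radial interval of relative length $c_1$ and a piece of the sphere of size $c_1m$. Call a triple of cells $(\Gamma_1,\Gamma_2,\Gamma_3)$ \emph{resonant} if it contains a point $(\eta,\xi,\xi+\eta)$ with $|\Phi|\le3L$. Only such triples contribute. By Lemma \ref{geo} the three directions are within $O(m)$ of each other, so each cell belongs to $O(1)$ resonant triples.

For a resonant triple, $A^{-1}\Gamma_1$ has diameter $O(c_1)$, while $A^{-1}\Gamma_2$ and $A^{-1}\Gamma_3$ have diameter $O(c_1\mu/\la)$. By \eqref{grad}, $|\Phi(\eta,\xi)|\lec c_1\la\mu m$ whenever $\eta\in\Gamma_1$ and either $\xi\in\Gamma_2$ or $\xi+\eta\in\Gamma_3$. So Lemma \ref{geo} applies at all these points, with mutually comparable dilations $A$. We subdivide $\Gamma_2$ and $\Gamma_3$ by a grid of \emph{boxes} $Q$, the translates of $A[0,c_1)^d$.

Each $f_j^{<L}$ is an average of the translates $e^{-it'H}f_j(\cdot-t')$. It therefore suffices to bound the sum $T^{\rm res}$ of the contributions of the resonant triples, uniformly over such translates. By (V1) we may assume that $f_j$ has $N_j$ steps of norm at most $1$, provided that we obtain the asserted bounds with an extra factor $(N_1N_2N_3)^{1/2-c}$ for some $c>0$. Translation and multiplication by $1_I$ only alter the intervals of a step wave, and our bounds will not depend on those. Let $N=\max N_j$. Divide the time support of $f_2$ into $O(N)$ intervals $J$ on which all three functions are free waves.

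We pair the factor with the most steps against the product $F$ of the other two. The integral is then at most $\sum_J\|\int_Je^{itH}Fdt\|_2$. Expand the square of each norm, and split it smoothly into $|t-t'|\lec R$ and dyadic pieces $|t-t'|\sim R'\ge R$. Young's and H\"older's inequalities give
\begin{equation}\label{split}
 \sum_J\Big\|\int_Je^{itH}Fdt\Big\|_2\lec(NR)^{1/2-\ep}\|F\|_{L^qL^2}+N^{1/2}\Big(\sum_{R'\ge R}\mathcal B_{R'}(F)\Big)^{1/2},
\end{equation}
where $\mathcal B_{R}(F)=\sum_J|\int_J\int_J\chi(\frac{t-t'}{R})\LR{e^{it'H}F(t'),e^{itH}F(t)}dtdt'|$.

Suppose that $F$ is the product of two free waves whose frequencies lie in $\xi^j+A\,B(0,Cc_1)$, for the appropriate $j$. Rescale frequency by $A$ and time by $\tau$. Then the Fourier transform of $e^{itH}F$ becomes $\mathcal G$, with the following data:
\[
\begin{array}{c|c|c}
 F&(\phi_1,\phi_2,\phi_3)&(\La_0,\La_1,\La_2)\\\hline
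 f_1f_2&(H_1,\,H_2,\,H_3)&(\mu/\la,\,1,\,1)\\
 \bar f_1f_3&(-H_1(-\,\cdot),\,H_3,\,H_2)&(\mu/\la,\,1,\,1)\\
 f_3\bar f_2&(H_3,\,-H_2(-\,\cdot),\,H_1)&(1,\,\La,\,\mu/(\la\La))
\end{array}
\]
Subtracting $\phi_j(0)+\na\phi_2(0)\cdot x$ from each $\phi_j$ does not change $\mathcal G$. By Lemma \ref{geo}, a linear change of $(x_1,x_2)$, bounded with its inverse, then brings us to the setting of Lemma \ref{osc}. The rescaling contributes a factor $\tau^2\det A\le\la^{2\ka-1}$. Thus, for free waves of norm $1$,
\begin{equation}\label{long}
 \mathcal B_R(F)\lec\la^{2\ka-1}\La_0^{-1}\rho^{-0.48},\qquad R=\rho\tau/\La_1,\quad\rho\ge1 .
\end{equation}
For step waves, group the intervals $J$ by the pair of steps in force. This gives \eqref{long} multiplied by the squares of the two norms $[\,\cdot\,]$.

\emph{The case $N=N_3$ or $N=N_2$.} The two are alike, so let $N=N_3$. Fix a resonant triple, let $f_1',f_2'$ be the projections of $f_1,f_2$ to $\Gamma_1,\Gamma_2$, and put $F=f_1'f_2'$. Decompose $f_2'$ into boxes. Two boxes interact in $\mathcal B_R(F)$ only if $\Gamma_1+Q$ meets $\Gamma_1+Q'$. Each box has $O(1)$ such neighbors, and \eqref{long} applies to each pair by polarization. Hence $\mathcal B_{\rho\tau}(F)\lec\la^{2\ka}m^{-1}\rho^{-0.48}[f_1']^2[f_2']^2$. With \eqref{bil1}, we bound \eqref{split} by
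\begin{equation}\label{caseA}
 m^{-1/2-17\ep}\la^\ka N^{1/2}\big(\rho^{1/2}N^{-\ep}+\rho^{-0.24}\big)[f_1'][f_2'] .
\end{equation}
Take $\rho=N^\ep$ and sum over the resonant triples by Cauchy--Schwarz. Since $1/2+17\ep<11/18$, we get $|T^{\rm res}|\lec m^{-11/18}\la^\ka(N_1N_2)^{1/2}N^{1/2-\ep/5}$, as required.

\emph{The case $N=N_1$.} Only pairs of boxes $Q\subset\Gamma_2$, $Q'\subset\Gamma_3$ for which $Q'-Q$ meets $\Gamma_1$ contribute, and each box occurs in $O(1)$ pairs. Let $f_2',f_3'$ be the projections to such a pair and $F=f_3'\bar f_2'$. Apply \eqref{SS} with $p=2q$, and then Bernstein's inequality on a box of volume $\la^dm^{d-1}$, to put both factors in $L^{2q}L^4$. This gives
\[
 \tau^{1/2-\ep}\|F\|_{L^qL^2}\lec\tau^{1-1/q}\la^{d/2-2/q}m^{(d-1)/2-1/q}[f_2'][f_3']\le\la^{\ka-1/2}[f_2'][f_3'] .
\]
Take $R=\rho\tau/\La$ and use $1/\la\le\La/m$. By \eqref{long}, we bound \eqref{split} by
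\[
 m^{-1/2}\la^\ka N^{1/2}\big(\rho^{1/2}\La^\ep N^{-\ep}+\La^{1/2}\rho^{-0.24}\big)[f_2'][f_3'] .
\]
For $\rho=\La^{2/3}N^\ep$ the bracket is $\lec\La^{0.35}N^{-\ep/5}$. Summing over boxes and cells by Cauchy--Schwarz completes the proof of (i).

\emph{Summation in $\la$.} In (ii) we have $N_1=1$, and we treat the case $N_2\le N_3$, the other being alike. The cells $\Gamma_2$ do not depend on $\la$. Cutting $\hat\fy$ according to the size of its values, any $\fy\in L^2$ is a sum $\sum_\nu c_\nu\fy^\nu$ of $\nu$-atoms, with $\nu$ dyadic and $\sum|c_\nu|^2\lec\|\fy\|_2^2$ (cf.\ \cite[Lemma 5.1]{KT}). Apply this to each step of the projection of $f_2$ to $\Gamma_2$. The projection becomes $\sum_\nu f^{\nu}$. If $c(\Gamma_2,\nu)$ is the $\ell^2$ norm of the coefficients in $f^\nu$, then $\sum_{\Gamma_2,\nu}c(\Gamma_2,\nu)^2\lec N_2$.

Let $\om=\min(\la/\nu,\nu/\la)$. Estimate \eqref{bil1} holds for $f_1'f^\nu$ with last factor $c(\Gamma_2,\nu)$. By the second part of Lemma \ref{bil} and the triangle inequality, it also holds with $N^{1/2}\om^\ep c(\Gamma_2,\nu)$. So it holds with $N^{\ep/2}\om^{\ep^2}c(\Gamma_2,\nu)$, and the bracket in \eqref{caseA} becomes $\rho^{1/2}N^{-\ep/2}\om^{\ep^2}+\rho^{-0.24}$. Taking $\rho=N^{\ep/2}\om^{-\ep^2}$, we obtain
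\[
 |T^{\rm res}|\lec m^{-11/18}N^{1/2-\ep/10}\sum_{(\Gamma_1,\Gamma_2,\Gamma_3)}\sum_\nu\om^{\ep^2/5}\la^\ka\|\hat\fy_\la\|_{L^2(\Gamma_1)}\,c(\Gamma_2,\nu).
\]
Cauchy--Schwarz in the cells and Schur's test in $(\la,\nu)$ give (ii). \qed

\section{Cubic normal form at low frequency}

Let $P$ be a smooth radial Fourier cut-off, equal to $1$ on $|\xi|\le1$ and to $0$ on $|\xi|\ge2$. Write $\te=Pu=\te_1+i\te_2$ and $h=u-\te=h_1+ih_2$. We define
\begin{equation}\label{NF}
 y=y_1+iy_2=\mathcal N(u):=u+K\big(|u|^2+ic(u)\big),\qquad c(u)=\tfrac13\te_2^3+\te_2^2h_2 .
\end{equation}
Put $n=|\psi|^2-1=2u_1+|u|^2$ and $e=U^2|u|^2$. Then $n=2y_1+e$ and $(2-\Delta)y_1=n-\Delta u_1$. For a smooth solution of \eqref{equ},
\[
 \dot u_1=-\Delta u_2+nu_2,\qquad\dot u_2=-(2-\Delta)y_1-nu_1,\qquad\dot n=-2\na\cdot\big((1+u_1)\na u_2-u_2\na u_1\big).
\]
From $\dot y_1=K(\dot n-\Delta\dot u_1)$ we obtain
\[
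 \dot y_1=-\Delta u_2-K\na\cdot\big(2n\na u_2+\tfrac13\na u_2^3-u_1^2\na u_2+2u_1u_2\na u_1\big).
\]
For $\dot y_2=\dot u_2+K\dot c$ we use $\dot c=\te_2^2\dot u_2+2\te_2h_2P\dot u_2$ and the identities
\begin{gather*}
 nu_1=2y_1^2+(y_1+u_1)e-y_1|u|^2,\\
 \te_2^2(2-\Delta)y_1=(2-\Delta)(\te_2^2y_1)+\na\te_2^2\cdot\na y_1+\na\cdot(y_1\na\te_2^2).
\end{gather*}
The outcome is the system
\begin{equation}\label{eqy}
 \dot y_1=-\Delta y_2-K\na\cdot(4y_1\na y_2+G_1),\qquad\dot y_2=-(2-\Delta)y_1-2y_1^2-G_2,
\end{equation}
where
\begin{align*}
 G_1={}&-4y_1K\na c+2e\na u_2-u_1^2\na u_2+2u_1u_2\na u_1+\na(\te_2h_2^2+\tfrac13h_2^3),\\
 G_2={}&(y_1+u_1)e-y_1u_1^2-y_1(u_2+\te_2)h_2\\
 &+K\big[\na\te_2^2\cdot\na y_1+\na\cdot(y_1\na\te_2^2)+\te_2^2nu_1+2\te_2h_2P\big((2-\Delta)y_1+nu_1\big)\big].
\end{align*}
The correction $c$ has removed $\te_2^2\na u_2$ from $G_1$ and $\te_2^2y_1$ from $G_2$. These are the terms in which the slowly decaying function $\te_2^2$ would act as a potential. Finally $z=y_1+iUy_2=UV^{-1}y$ solves
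\begin{equation}\label{eqz}
 z=e^{-itH}z(0)-\mathcal D\big[\mathcal Q(z,z)+K\na\cdot G_1+iUG_2\big],
\end{equation}
with $\mathcal DF=\int_0^te^{-i(t-t')H}F(t')dt'$ and
\[
 \mathcal Q(z,z')=4K\na\cdot(\Re z\,\na U^{-1}\Im z')+2iU(\Re z\Re z').
\]

\section{Proof of the main theorem}\label{sec:proof}

Let $\al=\si-1\in[-\ka-1,\ka]$, and let $\be$ be the point of $[-\ka-\frac58,\ka-\frac38]$ nearest to $\al$. Put $\be^+=\max(\al,\be)$, $\be^-=\min(\al,\be)$ and $\ga=\max(\be^+,-\ka)$. Then
\[
 \be^+-\be^-\le\tfrac38,\qquad\be^+\le\ga\le\be^-+1,\qquad|\ga|\le\ka .
\]
We define
\[
 \|z\|_{X^a}^2=\sum_\la l^{2a}\LR\la^{2s}\|z_\la\|_{V^2_H}^2,\qquad\|z\|_Z^2=\sum_\la l^{2\al}\LR\la^{2s}\|z_\la\|^2_{L^\infty L^2},
\]
and solve \eqref{eqz} in the sum space $X=e^{-itH}H^{\al,s}+X^\be$, which is contained in $X^{\be^+}$. Near the upper end of \eqref{range}, the Duhamel term is thus better at low frequency than the free wave. This is why the lossless estimate (ii) of Theorem \ref{tri} is needed only for free waves.

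\subsection{Quadratic terms}
\begin{lemma}\label{quad}
$\|\mathcal D\mathcal Q(z,z')\|_{X^\be\cap Z}\lec\|z\|_X\|z'\|_X$.
\end{lemma}

\begin{proof}
Let both norms on the right be $1$. The pieces of $z,z'$ at frequency $\mu$ have $V^2_H$ norm at most $m^{-\be^+}\LR\mu^{-s}c_\mu$ with $\|c\|_{\ell^2}\lec1$. If the output has frequency $\nu$ and the larger input has frequency $\mu$, the multipliers in $\mathcal Q$ contribute a factor $\min(\nu,1)\LR\mu/\LR\nu$. We use (V3).

Suppose first that $\nu\sim\mu$, and sum over the frequency $\la\le\mu$ of the other input. Apply Theorem \ref{tri}(ii) to its free part for $\la\le m$, and (i) to the rest. The output is bounded in $V^2_H$ by
\[
 m^{7/18}\Big(1+\sum_{\la\le m}\La^{0.35}\la^{\ka-\be}+\sum_{\la>1}\la^{\ka-s}\Big)m^{-\be^+}\LR\mu^{-s}c_\mu\lec m^{-\be^-}\LR\mu^{-s}c_\mu,
\]
because $\ka-\be\ge3/8$ and $\ka-s\le-1/2$. So this part is in $X^{\be^-}\subset X^\be\cap Z$.

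Otherwise both inputs have frequency $\mu$ and the output has frequency $\la\ll\mu$. By (i), the $X^\be$ norm of this piece is at most a constant times
\[
 \LR\la^{s-1+\ka}\LR\mu^{1-2s}\,l^{\be+1+\ka}\La^{0.35}m^{-11/18-2\be^+}c_\mu^2\lec\LR\la^{-1/2}\La^{-1/40}c_\mu^2 .
\]
Here we used $s\ge1/2$, $\be+1+\ka\ge3/8$ and $\be+1+\ka-2\be^+\ge5/8$. The bound is summable in $\la$ and $\mu$.

It remains to bound the $Z$ norm of the outputs with $\la\le m$ when $\al<\be$. Since $\ka+\al+1\ge0$, duality and (ii) bound it, for each $\mu$, by $m^{\ka+\al+1-11/18-2\be}\LR\mu^{1-2s}c_\mu^2\le c_\mu^2$.
\end{proof}

\subsection{Higher order terms}
As in \cite{GNT1}, let $B^{a,b}_r$ be the space which is $\dot B^a_{r,2}$ at low frequency and $\dot B^b_{r,2}$ at high frequency. We abbreviate $B^b_{[\de]}=B_r^{\ga,b}$, where $d/r=d/2-\de$. Let $\Theta=\dot B^{d/2-1}_{2d/(d-2),1}$, which is an algebra contained in $L^\infty$. The next lemma is a variant of \cite[Lemma 4.1]{GNT1}.

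\begin{lemma}\label{prod}
Let $b\in\{s-1,s\}$ and $0\le\de\le2/3$. Let $\te$ and $h$ have Fourier support in $|\xi|\lec1$ and $|\xi|\ge1$, respectively. Then $\|\te\|_\Theta\lec\|\te\|_{\dot H^{\ka+1}}$, and:
\begin{enumerate}
\item[(1)] $B^s_{[\de_1]}\cdot B^b_{[\de_2]}\subset B^b_{[-\de_3]}$ if $(\de_1,\de_2,\de_3)$ is a permutation of $(0,\frac12,\frac12)$ or $(0,\frac12,1)$;
\item[(2)] $\|\te f\|_{B^b_{[0]}}\lec\|\te\|_{\dot H^{\ka+1}}\|f\|_{B^b_{[1/2]}}$ and $\|\te f\|_{B^b_{[\de]}}\lec\|\te\|_\Theta\|f\|_{B^b_{[\de]}}$;
\item[(3)] $\|hf\|_{B^{s-1}_{[\de]}}\lec\|h\|_{H^s}\|f\|_{B^s_{[\de]}}$ and $\|P(hf)\|_{B^s_{[\de]}}\lec\|h\|_{H^s}\|f\|_{B^{s-1}_{[\de]}}$;
\item[(4)] $\|uu'\|_{H^{\si,s-1}}+\|u'Pu\|_{H^{\si,s}}\lec\|u\|_{H^{\si,s}}\|u'\|_{H^{\si,s}}$, and the first norm can be replaced by that of $H^{\si-1,s-1}$ if $\si\le d/2-1$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first claim is Bernstein's inequality. For (1) and (2), pair the product with a test function and decompose dyadically. Two factors have comparable frequency $\mu$. The third, summed over frequencies $\lec\mu$, goes into the space $L^p$ dictated by H\"older's inequality, at the cost of $D$ derivatives.

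In (1), $D\in\{\ka,d/2-1\}$, so $|\ga|\le D\le s$, and $2\le p<\infty$, so $\dot B^0_{p,2}\subset L^p$. A third factor in $B^{a,a'}_r$ is thus bounded by $\mu^{D-a}$ for $\mu\le1$ and by $\mu^{\max(D-a',0)}$ for $\mu\ge1$. The three low frequency indices are $\ga,\ga,-\ga$, and the high frequency ones are $s,b,-b$ with $|b|\le s$. So the total power of $\mu$ is bounded, and Cauchy--Schwarz sums over $\mu$. In (2), $D=\ka+1$ or $d/2-1$, which exceeds $|\ga|$. When $\te$ is the third factor it lies in $L^{2d}$ or $L^\infty$, respectively. Otherwise $\mu\lec1$, and the same count applies.

For (3), the interactions of unequal frequencies are controlled by
\[
 \|h_{\le\mu}\|_\infty\lec\mu\|h\|_{H^s},\qquad\|h_\mu\|_r\lec\mu^\de\|h_\mu\|_2,\qquad\|f_{\le\mu}\|_\infty\lec\mu^{1-\de}\|f\|_{B^s_{[\de]}}\quad(\mu\gec1).
\]
For the others use $\|(h_\mu f_{\mu'})_\nu\|_r\lec\nu^{d/2}\|h_\mu\|_2\|f_{\mu'}\|_r$, together with $d/2+s-1\le2s$ and $2s-1\ge0$. The same inequality with $r=2$, and $\|u_{\le\mu}\|_\infty\lec m^{d/2-\si}\LR\mu\|u\|_{H^{\si,s}}$, give (4), since $1-d/2<\si<d/2$.
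\end{proof}

We introduce the space-time spaces
\begin{gather*}
 S^b=L^\infty B^b_{[0]}\cap L^3B^b_{[2/3]}\subset L^4B^b_{[1/2]},\qquad W^b=(L^3B^b_{[0]}\cap L^4B^b_{[0]})+L^2B^b_{[0]},\\
 S^b_*=L^1B^b_{[0]}+L^{4/3}B^b_{[-1/2]}+L^2B^b_{[-1]},\qquad Y=\{u:\ \na u\in S^{s-1},\ Pu\in L^3\Theta\}.
\end{gather*}
Then $S^s\subset Y$. If $u\in Y$, then $\te=Pu\in L^\infty\dot H^{\ka+1}\cap L^3\Theta$, and $\na\te$ and $h=u-\te$ lie in $S^s$. Lemma \ref{prod} and H\"older's inequality in time give, with the corresponding multilinear bounds,
\begin{equation}\label{rules}
\begin{gathered}
 \te S^b\subset S^b,\qquad uS^s\subset S^{s-1},\qquad P(uS^{s-1})\subset S^s,\qquad uS^b\subset W^b,\\
 W^sS^b+W^bS^s\subset S_*^b,\qquad\te^2W^b\subset S^b_* .
\end{gathered}
\end{equation}
Each $u$ or $\te$ may be replaced by its real or imaginary part.

Let $z\in X$ be small and $y=VU^{-1}z$. By \eqref{SS}, $y_1\in S^s$ and $\na y\in S^{s-1}$. By \eqref{SW} with $(p,r)=(3,2d/(d-2))$,
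\[
 \|Py\|_{L^3\Theta}\lec\sum_{\la\lec1}\la^{d/2-1}\la^{2/3}\la^{-1-\ka}\|z\|_X=\sum_{\la\lec1}\la^{1/6}\|z\|_X .
\]
So $y\in Y$. By \eqref{rules}, $K|u|^2$ and $Kc(u)$ are bounded polynomial maps on $Y$. Hence \eqref{NF} has a unique small solution $u\in Y$, which is an analytic function of $z$.

\begin{lemma}\label{cubic}
The map $z\mapsto\mathcal D[K\na\cdot G_1+iUG_2]$ is analytic from a ball of $X$ to $X^{\be^-}$, and it is $O(\|z\|_X^3)$.
\end{lemma}

\begin{proof}
Let $w=|u|^2-|\te|^2=\Re((\bar u+\bar\te)h)$ and $w'=K\na\cdot\Re(\bar\te\na\te)$. By \eqref{rules}, $w\in W^s\cap S^{s-1}$ and $w'\in W^s\cap S^s$. Therefore
\[
 e=U^2w-2w'\in W^s\cap S^{s-1},\qquad u_1+\tfrac12|\te|^2=y_1-Kw-w'\in S^s .
\]
The second relation implies $u_1W^b\subset S_*^b$. We also have $n\in S^{s-1}$, $P(nu_1)\in S^s$ and $\na c\in W^{s-1}$.

In $G_1$, the first two terms lie in $S^sW^s$ and $W^sS^{s-1}$, the next two in $u_1W^{s-1}$, and the last in $\na(W^sS^s)$. So $G_1\in S_*^{s-1}$. The first line of $G_2$ lies in $S^sW^s+u_1W^s$. The four terms in its bracket lie in $W^sS^{s-1}$, $\na(W^sS^s)$, $u_1W^{s-1}$ and $W^sS^s$. So $G_2\in S^s_*$. Every term is at least cubic.

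The operators $K\na$ and $U$ lower the low frequency index from $\ga$ to $\ga-1$. By (V3), \eqref{SS} for step waves and Minkowski's inequality, the Duhamel term lies in $X^{\ga-1}\subset X^{\be^-}$.
\end{proof}

\subsection{Conclusion}
\emph{Construction.} By Lemma \ref{prod}(4), $\mathcal N$ is an analytic diffeomorphism near $0$ in $H^{\si,s}$. Also
\begin{equation}\label{Mz}
 Mu=U^{-1}z-iKc(u).
\end{equation}
So the hypothesis of Theorem \ref{main} says that $z(0)$ is small in $H^{\al,s}$, and every small $z(0)$ arises in this way. By Lemmas \ref{quad} and \ref{cubic}, \eqref{eqz} is a contraction on a small ball of $X$. Its solution depends analytically on $z(0)$, and $z-e^{-itH}z(0)$ is quadratically small in $X^\be\cap Z$. Each dyadic piece of $e^{itH}z(t)$ is continuous and has finite $2$-variation, so it has limits at $\pm\infty$. By the bound in $Z$ and dominated convergence, $e^{itH}z(t)$ is continuous on $[-\infty,\infty]$ with values in $H^{\al,s}$. Call its limits $Uv_\pm$. The map $z(0)\mapsto e^{itH}z(t)$ differs from the identity by a map with small Lipschitz constant, uniformly for $t\in[-\infty,\infty]$.

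Set $u(t)=\mathcal N^{-1}(y(t))\in H^{\si,s}$. This agrees with the function found in $Y$, since the small solution of \eqref{NF} in $H^{\ka+1,s}$ is unique. By \eqref{Mz}, the map $U^{-1}z\mapsto Mu$ is also a small Lipschitz perturbation of the identity. This proves the statements on smallness, continuity and the wave operators. If $\si\le d/2-1$, Lemma \ref{prod}(4) gives the same for $V^{-1}u=Mu-U^{-1}K|u|^2$.

\emph{The function $u$ solves \eqref{equ}.} Write \eqref{equ} as $\dot u=\mathcal F(u)$. Section 4 shows that the right side of \eqref{eqy} is $\mathcal N'(u)\mathcal F(u)$. For large $s$, $\mathcal N$ is a local diffeomorphism of the algebra $H^{\ka+1,s-2}$, and $y$ is $C^1$ in that space, so $\dot u=\mathcal F(u)$. For general $s$, take data $a\fy$, where $\fy$ is small in $H^{\al,s}$, $\hat\fy\in C_0^\infty(\R^d\setminus0)$ and $a\in[-1,1]$. The distribution $\dot u-\mathcal F(u)$ is analytic in $a$. It vanishes for small $|a|$ by the case of large $s$, hence also for $a=1$. Density and continuous dependence extend this to all small data.

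The solution is unique among $u\in C(\R;H^{\ka+1,s})$ with $h\in L^4_{loc}B^s_{[1/2]}$. Indeed, by Lemma \ref{prod} with $\ga=\ka$ and $\si=\ka+1$, the terms of $(|\psi|^2-1)\psi$ of degree at most $2$ in $h$ lie in $L^2_{loc}H^{\ka+1,s}$, and the cubic one lies in $L^{4/3}_{loc}B^s_{[-1/2]}$. The Strichartz estimates for $e^{it\Delta}$ then show, on short intervals, that the difference of two solutions vanishes.

\emph{Asymptotics.} Let $u^\pm=Ve^{-itH}v_\pm$. As $t\to\pm\infty$,
\begin{equation}\label{decay}
 \||u^\pm|^2\|_{H^{\si,s-1}}+\|c(u^\pm)\|_{H^{\si,s}}\to0,
\end{equation}
and the first norm can be replaced by that of $H^{\si-1,s-1}$ if $\si\le d/2-1$. By Lemma \ref{prod}(4) it suffices to check this for $\hat v_\pm\in C_0^\infty(\R^d\setminus0)$. In that case \eqref{disp} shows that the products tend to $0$ in every $W^{k,p}$ with $p>1$, which is enough because $\si-1>-d/2$. Thus $\mathcal N(u^\pm)-u^\pm\to0$ in $H^{\si,s}$. Since $\mathcal N(u)-u^\pm\to0$ as well, we get $u-u^\pm\to0$. Hence \eqref{decay} also holds for $u$. With \eqref{Mz} this gives \eqref{scat}, and its version for $V^{-1}$. Theorem \ref{main} is proved. \qed

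\begin{proof}[Proof of Corollary \ref{cor}]
Take $\si=s=1$, so that $H^{\si,s}=\dot H^1$. Lemma \ref{prod}(4) gives $\|U(uu')\|_2\lec\|u\|_{\dot H^1}\|u'\|_{\dot H^1}$. Since $n=2y_1+U^2|u|^2$, the energy is small exactly when $u$ and $Mu$ are small in $\dot H^1$, and the energy distance is then equivalent to $\|Mu-Mu'\|_{\dot H^1}$. By uniqueness in the energy space \cite{Ge,KOPV}, the solution is the one of Theorem \ref{main}. We have $U^2|u|^2\to0$ in $L^2$ by \eqref{decay} for $u$, so the convergence follows from \eqref{scat}. Letting $t\to\pm\infty$ in the conserved energy gives $E(\psi)=\|\na u^\pm\|_2^2+2\|\Re u^\pm\|_2^2=\|\na v_\pm\|_2^2$. So the local homeomorphism maps the two small balls onto each other.
\end{proof}

\section{Optimality of the range}

We prove Theorem \ref{sharp}. Apply Section \ref{sec:proof} with $\al=-\ka-1$ for (i) and with $\al=\ka$ for (ii). Let $UMu(0)=\de\fy$ with $\|\fy\|_{H^{\al,s}}\lec1$, and let $f=e^{-itH}\fy$. By Lemmas \ref{quad}, \ref{cubic} and \eqref{Mz},
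\begin{equation}\label{taylor}
 UMu=\de f-\de^2\mathcal D\mathcal Q(f,f)+O(\de^3)\quad\text{in }L^\infty H^{\al,s},
\end{equation}
uniformly in $\fy$. Fix unit vectors $\xi_0,\om_0$ with $\na H(\xi_0)\cdot\om_0=\sqrt2$, which is possible since $H'(1)>\sqrt2$. For small $\la$ let
\[
 \Omega=\{\eta:\ |\eta-\la\om_0|\le\la/10,\ \ |\na H(\xi_0)\cdot\eta-\sqrt2|\eta||\le\la^2\}.
\]
Then $|\Omega|\sim\la^{d+1}$. For $\eta\in\Omega$ and $|\xi-\xi_0|\le2\la$ we have $\xi_0\cdot\eta\sim\la$ and $|\Phi(\eta,\xi)|\lec\la^2$. Let $T=c\la^{-2}$ with $c$ small, so that $e^{\pm it\Phi}$ stays close to $1$ for $0\le t\le T$.

For (i), take $\hat\fy=\la^{-d/2}1_{B(\xi_0,2\la)}$. At frequencies $\eta\in\Omega$ only the product $f\bar f$ contributes to $\mathcal Q(f,f)$. Its symbol is
\[
 i\big(\xi_0\cdot\eta/U(\xi_0)+|\eta|/\sqrt2\big)+O(\la^2).
\]
There is no cancellation, so the Fourier transform of $\mathcal D\mathcal Q(f,f)(T)$ is $\gec T\la$ in modulus on $\Omega$. Its norm in $L^2(\Omega)$ is therefore $\gec\la^{\ka+1}$. For small $\de$, \eqref{taylor} gives $\|Mu(T)\|_{H^{\si,s}}\gec\de^2\la^{\si+\ka}$. This tends to $\infty$ as $\la\to0$, while $\|Mu(0)\|_{H^{\si,s}}\sim\de$.

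For (ii), compare the data $\de\fy$ and $\de(\fy+\fy')$, where
\[
 \hat\fy=\la^{-d/2}1_{B(\xi_0,\la/4)},\qquad\hat\fy'=\la^{-\ka-(d+1)/2}1_\Omega .
\]
Both are bounded in $H^{\ka,s}$, and $\|U^{-1}\fy'\|_{H^{\si,s}}\sim\la^{\si-1-\ka}\to0$. On the ball $B=B(\xi_0+\la\om_0,\la/10)$ the linear terms in \eqref{taylor} vanish. The only quadratic contribution comes from the product of $e^{-itH}\fy$ and $e^{-itH}\fy'$ in the second solution. Its symbol is
\[
 i\Big(\frac1{3U(\xi_0)}+\frac{\xi_0\cdot\eta}{3U(\eta)}+U(\xi_0)\Big)+O(\la).
\]
Again there is no cancellation. At time $T$ this contribution has Fourier transform of modulus $\gec T\la^{-d/2}\|\hat\fy'\|_{L^1}\sim\la^{-d/2}$ on $B$. By \eqref{taylor}, the two values of $Mu(T)$ differ by $\gec\de^2$ in $L^2$ at frequency $1$, uniformly in $\la$. \qed

\end{document}
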